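\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\GG{{\mathbb G}}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\K{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\R{{\mathcal R}}
\def\kk{{\mathbf k}}
\def\e{{\mathbf e}}
\def\m{{\mathbf m}}
\def\n{{\mathbf n}}
\def\p{{\mathbf p}}
\def\1{{\mathbf 1}}
\def\Reg{\operatorname{\mathbf{reg}}}
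\def\rank{\operatorname{rank}}

\begin{document}

\title[Multigraded local cohomology and Riemann-Roch]{Multigraded local cohomology, regularity and the Riemann-Roch problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multigraded regularity and the multigraded $a^*$-invariant locate orthants on which the local cohomology of a $\ZZ^k$-graded module vanishes. We study what can happen outside these orthants. Over any field, a function on the hyperplane $n_1+\dots+n_k=0$ is the restriction of the Hilbert function of a module $H^i_B(F)$ if and only if it is the nullity of a family of matrices computable in logarithmic space. In characteristic zero, the same functions answer the Riemann-Roch problem in unrestricted dimension: they are exactly the functions $h^i(Y,\cL^n)$, for any given $i\ge1$, with $Y$ smooth and $\cL$ nef and big, and up to polynomials they are exactly the functions $h^0(Y,\cL^n)$. For instance, $h^0(Y,\cL^n)$ can be a polynomial plus the number of primes up to $n$. We show that the zero sets of these functions appear in the boundary of the multigraded regularity of coherent sheaves, and we deduce several undecidability results.
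\end{abstract}
\maketitle

\section{Introduction}

\subsection{Objective.} Let $S$ be the standard $\NN^k$-graded coordinate ring of $X=\PP^{N_1}\times\dots\times\PP^{N_k}$ over a field $\kk$, let $B$ be its irrelevant ideal, and let $F$ be a finitely generated $\ZZ^k$-graded $S$-module. The graded pieces $H^i_B(F)_\n$ record the cohomology of all twists of the sheaf associated to $F$. When $k=1$, their dimensions are zero for $n\gg0$ and polynomial for $n\ll0$. For $k\ge2$ no comparable description has been available. H\`a \cite{ha} singled out the difficulty of describing the vanishing of these pieces by finitely many vectors as the main obstacle in comparing the multigraded regularity of Maclagan and Smith \cite{ms} with the minimal free resolution. The goal of this paper is to determine which vanishing patterns, and which dimension functions, actually occur.

Most of what is known concerns vanishing on translates of $\NN^k$. Bounds for such regions were given by H\`a \cite{ha} and by Botbol and Chardin \cite{bc}. Bruce, Cranton Heller and Sayrafi \cite{bchs} characterized multigraded regularity through resolutions of truncations. Chardin and Holanda \cite{cho} described the union of the supports of the $H^i_B(F)$ after adding $-\NN^k$, and they observed that the support itself is delicate even for a bilinear hypersurface in $\PP^2\times\PP^2$. In the opposite direction, the counterexamples to tameness in \cite{ch,cchs} exhibit periodic patterns, patterns governed by powers of the characteristic, and irrational growth rates.

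The question is closely tied to a classical one. Every line bundle $\cL$ on a projective variety $Y$ is the restriction of $\cO(1,-1)$ under an embedding in a product of two projective spaces. Our problem therefore contains the \emph{Riemann-Roch problem}, which asks for the nature of the function $n\mapsto h^0(Y,\cL^n)$. For an effective divisor on a smooth surface in characteristic zero, Zariski \cite{z} and Cutkosky and Srinivas \cite{cs} proved that this function is eventually a polynomial plus a periodic function. In higher dimension the leading coefficient can be irrational \cite{cs}, and attention has largely turned to asymptotic invariants (see \cite{ku,laz}).

Our answer to both problems uses the following class of functions. For $\n\in\ZZ^r$ put $\|\n\|=2+\sum_l|n_l|$, and let $D$ be either $\ZZ^r$ or the set $\NN_+^r$ of vectors with positive coordinates.

\begin{defn}\label{nullity-def}
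A function $g:D\to\NN$ is a \emph{log-space function} if some Turing machine, given $\n$ in binary, computes $g(\n)$ in binary using $O(\log\|\n\|)$ tape cells in all.

A family $(A_\n)_{\n\in D}$ of matrices over $\kk$ is \emph{uniform} if
\begin{enumerate}
\item the numbers of rows and of columns of $A_\n$ are log-space functions;
\item all entries lie in one finite subset of $\kk$, and some Turing machine, given $\n$ and a position, names the entry in that position using $O(\log\|\n\|)$ tape cells.
\end{enumerate}
A \emph{nullity function} is a function $\n\mapsto\dim_\kk\ker A_\n$ with $(A_\n)$ uniform.
\end{defn}

\begin{remark}\label{examples}
Every log-space function $g$ is a nullity function, as one sees from the zero matrix with $g(\n)$ columns. Examples are the indicator function of the primes, the number $\pi(n)$ of primes up to $n$, the functions $\lfloor n^{3/2}\rfloor$ and $\lfloor\log_2n\rfloor$, and $\gcd(n_1,n_2)$. On the other hand, over $\QQ$ or a finite field, Gaussian elimination computes any nullity function in time polynomial in $\|\n\|$.
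\end{remark}

\subsection{Results and techniques.} Our first main result, Theorem \ref{main}, holds over every field. Fix $k\ge2$ and $i\ge1$, and write $|\n|$ for the sum of the coordinates of $\n$. We prove that $f:\ZZ^{k-1}\to\NN$ is a nullity function if and only if there are $S$ and $F$ as above with
$$\dim_\kk H^i_B(F)_{(\n,-|\n|)}=f(\n)\quad\text{for all }\n\in\ZZ^{k-1}.$$
The hyperplane cannot be replaced by a subgroup of larger rank, since $H^i_B(F)$ vanishes on a translate of $\NN^k$.

Our second main result, Theorem \ref{rr}, concerns the Riemann-Roch problem in characteristic zero. For every nullity function $f:\NN_+^r\to\NN$ and every $i\ge0$, there are a smooth projective variety $Y$ and nef and big line bundles $\cL_1,\dots,\cL_r$ on $Y$ such that, for all $\n\in\NN_+^r$,
$$h^i(Y,\cL_1^{n_1}\otimes\dots\otimes\cL_r^{n_r})=\begin{cases} f(\n)&\text{if } i\ge1,\\ f(\n)+\text{a polynomial in }\n&\text{if } i=0.\end{cases}$$
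Conversely, the left hand side is a nullity function for arbitrary line bundles on any projective scheme. The dimension of $Y$ depends on $f$. We do not determine which functions occur in a given dimension, nor which polynomials can occur when $i=0$.

Our third result returns to multigraded regularity. For a module with nonzero associated sheaf, the regularity region has finitely many minimal elements \cite{bchs2}. For sheaves the situation is very different. In Theorem \ref{regthm} we show, in characteristic zero, that a set $\Omega\subseteq\NN_+$ is the zero set of a nullity function if and only if some coherent sheaf $\F$ on a product of two projective spaces satisfies, for $n\gg0$,
$$\min\{m \mid (n,m)\in\Reg(\F)\}=\begin{cases}-2n&\text{if } n\in\Omega,\\ -2n+1&\text{if } n\notin\Omega.\end{cases}$$
Consequently, simple questions about one fixed line bundle, or about the regularity of one fixed sheaf, can be undecidable (Corollary \ref{undec}).

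The proofs rest on the two truncated shifts ``multiply by $x/y$'' and ``multiply by $y/x$'' on binary forms of degree $n$. These operators do not commute, and the failure detects the monomials $x^n$ and $y^n$. The exponent of a monomial can thus serve as a counter which is increased, decreased and tested for zero. The shifts are not induced by maps of sheaves on $\PP^1$. The key observation is that their graphs are cut out by maps of sheaves once two suitable ruled surfaces are attached to $\PP^1$. A separate argument, using Fujita's vanishing theorem and a double cover, absorbs an arbitrary coherent sheaf into the structure sheaf of a smooth variety.

Several ideas come from elsewhere. The equivalence of bounded counters and logarithmic space is classical \cite{hart,minsky}, and the complexity of matrix rank was analyzed in \cite{abo}. Grabowski \cite{gr} read computations off dimensions of kernels in his work on $\ell^2$-Betti numbers. Split projective bundles and non-torsion line bundles of degree zero have been sources of examples since the work of Zariski and Cutkosky (see \cite[\S2.3]{laz}). A result of similar flavor in algebraic dynamics, realizing bounded Diophantine sets as return sets, was recently proved by Bell \cite{bell}.

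\subsection{Outline of the paper.} Section \ref{prelim} fixes notation and states the results that we quote. In Section \ref{lc-sec} we first show that local cohomology produces only nullity functions (\S\ref{nec-sub}). We then express nullity functions by shift operators (\S\ref{shift-sub}), realize these operators geometrically (\S\ref{geom-sub}), and prove the first main theorem (\S\ref{main-sub}). Section \ref{rr-sec} treats the Riemann-Roch problem. Section \ref{reg-sec} is devoted to multigraded regularity and to undecidability.

\section{Preliminaries}\label{prelim}

Unless stated otherwise, $\kk$ is an arbitrary field. Varieties are geometrically integral, and $N_l\ge1$ for all $l$. We write $\e_1,\e_2,\dots$ for the standard basis vectors and $\1=(1,\dots,1)$, and we compare vectors coordinatewise. For line bundles $\cL_1,\dots,\cL_r$ we put $\cL^\n=\bigotimes_l\cL_l^{n_l}$. Pullbacks of line bundles are often denoted by the same letter. On $\PP(\E)$, the direct image of $\cO(n)$ is $\operatorname{Sym}^n\E$ for $n\ge0$.

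If $\F$ is the sheaf on $X$ associated to $F$, then the Serre-Grothendieck correspondence gives $H^{i}_B(F)_\n\simeq H^{i-1}(X,\F(\n))$ for $i\ge2$. The same holds for $i=1$ whenever $F_\n=0$.

Following \cite{ms}, a coherent sheaf $\F$ on $X$ is \emph{$\m$-regular} if $H^i(X,\F(\n-\p))=0$ for all $i\ge1$, all $\n\ge\m$ and all $\p\in\NN^k$ with $|\p|=i$. The set of such $\m$ is denoted by $\Reg(\F)$. By the multigraded form of Mumford's lemma \cite[Theorem 2.1]{hss}, it is enough to check the vanishing for $\n=\m$.

We shall use \emph{Fujita's vanishing theorem} \cite[Theorem 1.4.35]{laz}. If $\G$ is a coherent sheaf and $\A$ is an ample line bundle on a projective scheme, then there is $t_0$ such that $\G\otimes\A^t\otimes\cL$ has no higher cohomology for all $t\ge t_0$ and all nef line bundles $\cL$.

We also need two facts of linear algebra, valid over any field.
\begin{enumerate}
\item[(Mu)] Let $M$ be a symmetric $N\times N$ matrix over $\kk$, let $t,z$ be indeterminates, and let $\Delta=\operatorname{diag}(1,t,\dots,t^{N-1})$. Then $0$ is an eigenvalue of $\Delta M$ of algebraic multiplicity $N-\rank M$. Equivalently, $\det(I-z\Delta M)$ has degree $\rank M$ in $z$ (Mulmuley \cite{mul}).
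\item[(MV)] There is an acyclic directed graph, constructible in space $O(\log N)$, with edges labelled by $\pm1$ or by entries of the generic $N\times N$ matrix, such that the determinant is the path sum between two distinguished vertices (Mahajan and Vinay \cite{mv}). Here the \emph{path sum} is the sum, over all directed paths, of the product of the labels.
\end{enumerate}

Nullity functions are clearly preserved by sums, by integral affine substitutions in $\n$, and by changing finitely many values. The rows and columns of a uniform family may be indexed by any sets of strings of length $O(\log\|\n\|)$ that are recognizable in that space, because the $p$th member of such a set can be found by counting.

\section{Local cohomology modules and nullity functions}\label{lc-sec}

In this section we characterize the Hilbert functions of the modules $H^i_B(F)$ on the hyperplane of total degree zero.

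\subsection{From the minimal free resolution to uniform matrices.}\label{nec-sub} Cohomology is a kernel modulo an image, so we begin with a lemma on subtraction. Its proof uses standard techniques from the complexity theory of rank (cf. \cite{abo}).

\begin{lemma}\label{subtract}
If $f$ is a nullity function and $g$ is a log-space function, then $\max\{f-g,0\}$ is a nullity function.
\end{lemma}

\begin{proof}
Let $f(\n)=\dim\ker A_\n$, where $A_\n$ has $\nu$ columns. Put $M=\left(\begin{smallmatrix}0&A_\n\\ A_\n^{T}&0\end{smallmatrix}\right)$ and let $N$ be its size. By (Mu), we have $f(\n)\ge j$ if and only if the coefficient of $t^az^b$ in $\det(I-z\Delta M)$ vanishes for all $a$ and all $b>2(\nu-j)$.

Each entry of $I-z\Delta M$ is a scalar from a fixed finite set times a monomial in $t,z$. Substitute these entries in the graph of (MV), subdividing multiple edges if there are any, and call the distinguished vertices $v_0,v_1$. Replace each vertex $v$ by copies $(v,a,b)$ with $0\le a\le N^2$ and $0\le b\le N$. Replace an edge $v\to v'$ labelled $\sigma t^{a'}z^{b'}$ by the edges $(v,a,b)\to(v',a+a',b+b')$ labelled $\sigma$. The coefficient of $t^az^b$ in the determinant is now the path sum from $(v_0,0,0)$ to $(v_1,a,b)$.

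Take an unknown $u_w$ for each vertex $w$ of the new graph. For $w\ne(v_0,0,0)$, impose the equation $u_w=\sum\sigma u_{w'}$, the sum being over the edges $w'\to w$ and $\sigma$ denoting the label. Since the graph is acyclic, the solution space is a line, spanned by the vector of path sums from $(v_0,0,0)$. Now add the equations $u_{(v_1,a,b)}=0$ for $b>2(\nu-j)$. The resulting system has nullity $1$ if $f(\n)\ge j$ and nullity $0$ otherwise. The direct sum of these systems over $g(\n)<j\le\nu$ is uniform and has nullity $\max\{f(\n)-g(\n),0\}$.
\end{proof}

The next proof truncates the \v{C}ech complex, in the spirit of \cite{ems}.

\begin{proposition}\label{necessary}
Let $F$ be a finitely generated $\ZZ^k$-graded $S$-module. For each $i$, the function $\n\mapsto\dim_\kk H^i_B(F)_\n$ is a nullity function on $\ZZ^k$.
\end{proposition}

\begin{proof}
Let $\check C$ be the \v{C}ech complex of $S$ on the monomial generators of $B$. It is graded by exponent vectors of Laurent monomials. Let $\check C(t)$ be the subcomplex of $S$-modules spanned by the monomials all of whose exponents are at least $-t$.

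By K\"unneth's formula, an exponent vector contributes to $H^*_B(S)$ only if, in each of the $k$ sets of variables, its entries are all negative or all nonnegative. In degree $\n$ such a vector has all entries at least $-\|\n\|$. Thus $\check C(t)\to\check C$ is a quasi-isomorphism in degree $\n$ whenever $t\ge\|\n\|$.

Let $\GG$ be the minimal free resolution of $F$, and let $t_0$ be the maximum of $\|\p\|$ over its summands $S(-\p)$. The total complex of $\check C\otimes\GG$ computes $H^*_B(F)$. Hence $H^*_B(F)_\n$ is the cohomology of the total complex
$$(K_\n,\partial_\n)=\big(\check C(\|\n\|+t_0)\otimes\GG\big)_\n.$$
A basis element of $K_\n$ is given by a summand of $\check C$, a basis element of $\GG$, and an exponent vector with entries of size $O(\|\n\|)$. In this basis, every entry of $\partial_\n$ is $0$, $\pm1$, or plus or minus a coefficient of a polynomial occurring in the differential of $\GG$. The entry is found by subtracting two exponent vectors. So each family $(\partial^i_\n)$ is uniform. Since
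$$\dim H^i_B(F)_\n=\dim\ker \partial^i_\n+\dim\ker \partial^{i-1}_\n-\dim K^{i-1}_\n,$$
the conclusion follows from Lemma \ref{subtract}.
\end{proof}

\subsection{Shift systems.}\label{shift-sub} We now put nullity functions into a normal form which does not mention Turing machines. Let $W_n$ be the space of binary forms of degree $n$, with basis $w_\alpha=x^\alpha y^{n-\alpha}$ for $0\le\alpha\le n$. Define operators on $W_n$ by
$$Jw_\alpha=w_{\alpha+1},\qquad J^*w_\alpha=w_{\alpha-1},\qquad\text{where } w_{-1}=w_{n+1}=0.$$
Consider indices $j=1,\dots,c$, called \emph{counters}, each having a \emph{type} $l(j)\in\{1,\dots,r\}$. For $\m\in\NN_+^r$ put
$$U_\m=W_{m_{l(1)}}\otimes\dots\otimes W_{m_{l(c)}},$$
and let $J_j$ and $J_j^*$ act on the $j$th factor.

\begin{defn}
A \emph{shift system} consists of finitely many unknowns $u_p\in U_\m$ and finitely many equations, independent of $\m$, each having one of the forms
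$$\textstyle\sum_pa_pu_p=0\ \ (a_p\in\kk),\qquad u_q=J_ju_p,\qquad u_q=J_j^*u_p.$$
\end{defn}

\begin{proposition}\label{normalform}
For every nullity function $f:\NN_+^r\to\NN$ there is a shift system whose solution space has dimension $f(\m)$ for all $\m\in\NN_+^r$.
\end{proposition}

\begin{proof}
Call an operator between direct sums of copies of $U_\m$ \emph{local} if it is given by a matrix of noncommutative polynomials in the $J_j,J_j^*$ which does not depend on $\m$. The common kernel of finitely many local operators is isomorphic to the solution space of a shift system. Indeed, one introduces a new unknown for each word of bounded length applied to each old unknown, and the new unknowns are determined by the old ones. So it suffices to realize $f(\m)$ as the dimension of such a common kernel.

\emph{Step 1: counter machines.} A \emph{machine} has finitely many states and finitely many counters, the $j$th of which holds an integer in $[0,m_{l(j)}]$. It has finitely many instructions. An instruction applies in a specified state, subject to a condition on which counters are at $0$ and which are at their upper bound. It selects a new state, changes each counter by $0$ or $\pm1$, and carries a weight in $\kk$. Several instructions may apply to one configuration, and a move which leaves the allowed range is discarded.

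The configurations form a basis of a direct sum of copies of $U_\m$, one for each state. The \emph{transition operator} sends a configuration to the weighted sum of its successors. It is local, because $1-JJ^*$ and $1-J^*J$ are the coordinate projections of $W_n$ onto $\kk w_0$ and $\kk w_n$.

Such a machine can carry out deterministically any Turing computation in space $O(\log\|\m\|)$ whose input consists of $\m$ and the contents of some counters. We recall the argument (cf. \cite{hart,minsky}). By running auxiliary counters of all types side by side, the machine finds a type whose bound $\mu\ge1$ is largest. A group of $h$ counters of that type stores an integer less than $(\mu+1)^h$, which can be increased by one, decreased by one and tested for zero. With the help of a second group it can be doubled and halved, so it serves as a stack of about $h\log_2(\mu+1)$ bits. Two stacks form a tape, and a fixed large $h$ provides enough space for every $\m$. The inputs are copied into such groups one unit at a time and are restored from auxiliary counters.

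\emph{Step 2: a machine which applies the matrix.} Write $f(\m)=\dim\ker A_\m$ with $(A_\m)$ uniform, and put $V=\prod_l(m_l+1)\ge2$. Choose $d\ge1$ such that $A_\m$ has at most $V^d$ rows and columns for all $\m$. By adding an identity block and then zero rows, we may assume that $A_\m$ has exactly $V^d$ columns and $V^{d+1}$ rows. A column index $q$ is then the content of a \emph{column register} made of $d$ counters of each type. A row index $p$ is the content of a \emph{row register} made of $d+1$ counters of each type.

Let $[\mathrm{start},q]$ be the configuration in the initial state with $q$ in the column register and all other counters zero. From there, our machine does the following.
\begin{enumerate}
\item It increases each row counter in turn an arbitrary number of times. Every row index $p$ is reached by exactly one run.
\item It computes the $(p,q)$ entry of $A_\m$ deterministically and executes an instruction whose weight is that entry.
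\item It resets all counters outside the row register to zero and enters a final state, whose only instruction changes nothing. Call this configuration $[\mathrm{stop},p]$.
\end{enumerate}
All other instructions have weight $1$. No run repeats a configuration before it reaches the final state. So there is a constant $b$ such that every run from $[\mathrm{start},q]$ of length $\tau=V^b-1$ ends in the final state. The transition operator $T$ therefore satisfies
\begin{equation}\label{Ttau}
T^\tau[\mathrm{start},q]=\sum_p(A_\m)_{pq}\,[\mathrm{stop},p].
\end{equation}

\emph{Step 3: a clock.} Configurations which do not arise from a correct start must not contribute to the kernel. To exclude them we use a second machine, with $b$ new counters of each type. Its state assigns a direction, up or down, to each counter. In one step, of weight $1$, it moves the first counter that can move in its direction, and reverses the directions of all earlier counters. If no counter can move, the configuration is \emph{expired} and no instruction applies.

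Define the digit of a counter to be its value if its direction is up, and its bound minus its value otherwise. Each step adds one to the mixed radix number formed by these digits, and the expired configurations are those for which this number is $\tau$. Hence the transition operator $K$ of the clock satisfies $K^{\tau+1}=0$. Let $\kappa$ be the configuration with all counters zero and all directions up. For $0\le t\le\tau$, the vector $K^t\kappa$ is a configuration, and it is expired only for $t=\tau$.

\emph{Step 4: the equations.} On the tensor product of the two configuration spaces, $T\otimes K$ is local and nilpotent. Let $\Pi$ be the coordinate projection onto the span of the vectors $[\mathrm{start},q]\otimes\kappa$. Let $\Pi'$ be the coordinate projection onto the span of the configurations with expired clock. Both are local. Consider the equations
$$(1-\Pi)(1-T\otimes K)v=0,\qquad \Pi'v=0.$$
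The first says that $v=\sum_{t=0}^\tau T^tu\otimes K^t\kappa$ for a unique $u$ in the span of the $[\mathrm{start},q]$. The second then says that $T^\tau u=0$. By (\ref{Ttau}), the solution space is isomorphic to $\ker A_\m$.
\end{proof}

\subsection{Shift systems as spaces of sections.}\label{geom-sub} Let $C$ be a smooth projective curve with a point $o\in C(\kk)$ and a line bundle $\N$ such that
$$H^0(C,\N^\alpha)=0\quad\text{for all }\alpha\ge1.$$
Over any field we may take $C=\PP^1$ and $\N=\cO(-1)$. A different choice will be made in Section \ref{rr-sec}. Consider the smooth threefold
$$P=\PP(\mathrm{pr}_1^*\N\oplus\mathrm{pr}_2^*\N)\longrightarrow C\times C.$$
Let $\Phi\simeq\PP^1$ be the fiber over $(o,o)$, with coordinates $x,y$ corresponding to the two summands, so that $H^0(\Phi,\cO(n))=W_n$. Let $D_x$ and $D_y$ be the preimages of $\{o\}\times C$ and $C\times\{o\}$, respectively. Both surfaces contain $\Phi$. For $n\ge0$ we have
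$$H^0(D_x,\cO(n))=\bigoplus_{\alpha=0}^nH^0(C,\N^{n-\alpha})\,x^\alpha y^{n-\alpha},$$
and similarly for $D_y$. Thus restriction to $\Phi$ gives isomorphisms
\begin{equation}\label{ends}
H^0(D_x,\cO(n))\simeq\kk x^n,\qquad H^0(D_y,\cO(n))\simeq\kk y^n.
\end{equation}
On $Q=P^c$, let $\cO_j(1)$ be the pullback of $\cO(1)$ from the $j$th factor, and put $\cL_l=\bigotimes_{l(j)=l}\cO_j(1)$.

\begin{proposition}\label{realize}
Let $f:\NN_+^r\to\NN$ be a nullity function. For a suitable nonempty set of counters, there is a coherent sheaf $\F$ on $Q$ with $h^0(Q,\F\otimes\cL^\m)=f(\m)$ for all $\m\in\NN_+^r$.
\end{proposition}

\begin{proof}
Take a shift system for $f$, as in Proposition \ref{normalform}. We have $H^0(\Phi^c,\cL^\m)=U_\m$. Comparing coefficients shows that, for $u,v\in W_n$,
\begin{equation}\label{graphs}
v=Ju\iff xu-yv\in\kk x^{n+1},\qquad v=J^*u\iff yu-xv\in\kk y^{n+1}.
\end{equation}
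Let $D_{x,j}$ and $D_{y,j}$ be the subvarieties of $Q$ obtained from $\Phi^c$ by replacing the $j$th factor with $D_x$ and $D_y$.

We define a map $\varphi:\F_0\to\F_1$ of coherent sheaves on $Q$. Each unknown $u_p$ contributes a summand $\cO_{\Phi^c}$ to $\F_0$. The equations contribute as follows.
\begin{enumerate}
\item An equation $\sum a_pu_p=0$ contributes a summand $\cO_{\Phi^c}$ to $\F_1$. The corresponding component of $\varphi$ is $\sum a_pu_p$.
\item An equation $u_q=J_ju_p$ contributes a summand $\cO_{D_{x,j}}\otimes\cO_j(1)$ to $\F_0$, whose sections we denote by $w$, and a summand $\cO_{\Phi^c}\otimes\cO_j(1)$ to $\F_1$. The corresponding component of $\varphi$ is $x_ju_p-y_ju_q-w|_{\Phi^c}$.
\item An equation $u_q=J_j^*u_p$ is treated as in (2), with $x$ and $y$ interchanged.
\end{enumerate}
Put $\F=\ker\varphi$. Then $H^0(\F\otimes\cL^\m)$ is the kernel of $H^0(\F_0\otimes\cL^\m)\to H^0(\F_1\otimes\cL^\m)$. By (\ref{ends}), (\ref{graphs}) and K\"unneth's formula, a global section $w$ which makes the component in (2) vanish exists if and only if $u_q=J_ju_p$, and it is then unique. The same applies to (3). Hence this kernel is isomorphic to the solution space of the shift system.
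\end{proof}

\subsection{Characterizing the Hilbert functions.}\label{main-sub} We can now prove our first main theorem.

\begin{theorem}\label{main}
Let $\kk$ be any field, let $k\ge2$ and $i\ge1$, and put $r=k-1$. For a function $f:\ZZ^r\to\NN$, the following are equivalent.
\begin{enumerate}
\item $f$ is a nullity function.
\item There are a projective scheme $Y$, a coherent sheaf $\F$ and line bundles $\cL_1,\dots,\cL_r$ on $Y$ with $h^{i-1}(Y,\F\otimes\cL^\n)=f(\n)$ for all $\n\in\ZZ^r$.
\item There are a standard $\NN^k$-graded polynomial ring $S$ and a finitely generated $\ZZ^k$-graded $S$-module $F$ with $\dim_\kk H^i_B(F)_{(\n,-|\n|)}=f(\n)$ for all $\n\in\ZZ^r$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), and suppose first that $i=1$. For each $l$ choose one of the substitutions $m_l=n_l+1$ and $m_l=-n_l$. The $2^r$ regions $\{\n\mid\m\ge\1\}$ obtained in this way partition $\ZZ^r$. On one of them, $f$ is a nullity function of $\m\in\NN_+^r$, and Proposition \ref{realize} gives $Q$, $\F$ and $\cL_1,\dots,\cL_r$. Note that $h^0(D_x,\cO(m-1))$ is $1$ for $m\ge1$ and $0$ for $m\le0$. Therefore the space of sections of
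$$(\F\otimes\cL^\m)\boxtimes\cO(m_1-1)\boxtimes\dots\boxtimes\cO(m_r-1)$$
on $Q\times D_x^r$ has dimension $f(\n)$ on the chosen region and is zero elsewhere. Since $\m$ is an affine function of $\n$, this family of sheaves has the form required in (2). The disjoint union over all regions proves (2) for $i=1$. For $i\ge2$, take the product with $\PP^{i-1}$ and the external tensor product with $\cO(-i)$, and use K\"unneth's formula.

Assume (2). Choose a very ample $\A$ such that all $\A\otimes\cL_l$ are very ample. Embed $Y$ in a product of $k$ projective spaces by $\A\otimes\cL_1,\dots,\A\otimes\cL_r,\A$. Then $\cO(\n,-|\n|)$ restricts to $\cL^\n$. Let $F$ be a finitely generated module whose associated sheaf is $\F$. After replacing $F$ by $\bigoplus_{\m\ge\1}F_\m$, we have $F_{(\n,-|\n|)}=0$ for all $\n$. Now (3) follows from the Serre-Grothendieck correspondence.

Finally, (3) implies (1) by Proposition \ref{necessary}.
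\end{proof}

\section{The Riemann-Roch problem}\label{rr-sec}

From now on, $\kk$ has characteristic zero. In this section we remove the sheaf $\F$ from Proposition \ref{realize}, so that only powers of line bundles on a smooth variety remain.

\subsection{From coherent sheaves to line bundles.} Throughout this subsection, $Q$ is any smooth projective variety of positive dimension, $\cL_1,\dots,\cL_r$ are nef line bundles on $Q$, and $\F$ is a coherent sheaf on $Q$. We first replace $\F$ by a vector bundle.

\begin{lemma}\label{bundle}
There are a nonzero vector bundle $\E$ on $Q$ and a polynomial $g$ such that, for all $\n\in\NN^r$,
$$h^0(\E\otimes\cL^\n)=h^0(\F\otimes\cL^\n)+g(\n),\qquad h^i(\E\otimes\cL^\n)=h^i(\F\otimes\cL^\n)\ \text{ for } i\ge1.$$
\end{lemma}

\begin{proof}
Let $\E_\bullet$ be a finite locally free resolution of $\F$. By Fujita's theorem, there is a very ample $\A$ such that $\A^t\otimes\cL^\n$ and all $\E_j\otimes\A^t\otimes\cL^\n$ have no higher cohomology for $t\ge1$ and $\n\in\NN^r$. Put $V=H^0(\A)$. The Koszul complex gives a finite right resolution $\cO_Q\to\K^\bullet$, where $\K^p=\bigwedge^{p+1}V^*\otimes\A^{p+1}$ for $p\ge0$.

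Let $\G^\bullet$ be the total complex of $\E_\bullet\otimes\K^\bullet$. Its only cohomology sheaf is $\F$, in degree $0$, and its terms are sums of bundles $\E_j\otimes\A^t$ with $t\ge1$. Let $\E=\ker(\G^0\to\G^1)$ and $\E'=\operatorname{im}(\G^{-1}\to\G^0)$. We have an exact sequence
$$0\to\E'\to\E\to\F\to0.$$
The sheaf $\E$ is locally free, since it has the finite right resolution $\G^0\to\G^1\to\cdots$ by vector bundles. The sheaf $\E'$ has the finite left resolution $\cdots\to\G^{-2}\to\G^{-1}$, so $\E'\otimes\cL^\n$ has no higher cohomology. The formulas follow with $g(\n)=\chi(\E'\otimes\cL^\n)$. To make sure that $\E\ne0$, we add $\A$ as a direct summand and adjust $g$.
\end{proof}

\begin{proposition}\label{absorb}
There are a smooth projective variety $Y$, nef and big line bundles $\widetilde\cL_1,\dots,\widetilde\cL_r$ on $Y$, and a polynomial $g$ such that, for all $\n\in\NN_+^r$,
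$$h^i(Y,\widetilde\cL^\n)=h^i(Q,\cL^\n)+h^i(Q,\F\otimes\cL^\n)+\begin{cases}g(\n)&\text{if } i=0,\\0&\text{if } i\ge1.\end{cases}$$
\end{proposition}

\begin{proof}
Take $\E$ as in Lemma \ref{bundle}, and put $Q'=\PP(\E)$ and $\M=\cO_{Q'}(1)$. Then
\begin{equation}\label{pushdown}
H^i(Q',\cL^\n)=H^i(Q,\cL^\n),\qquad H^i(Q',\M\otimes\cL^\n)=H^i(Q,\E\otimes\cL^\n).
\end{equation}
Choose a very ample $\A$ on $Q'$ such that $\A\otimes\M^{-2}$ is very ample, and such that $\A^t\otimes\cL^\n$ and $\M\otimes\A^t\otimes\cL^\n$ have no higher cohomology for $t\ge1$ and $\n\in\NN^r$. This is possible by Fujita's theorem.

Let $Z=\PP(\cO_{Q'}\oplus\A)$ and $\cH=\cO_Z(1)$. The bundle $Z\to Q'$ has a section $Z_0$ with $\cO(Z_0)=\cH\otimes\A^{-1}$. The line bundle $\cH$ is globally generated. It is also big, since $\cH^2=(\cH\otimes\A)(Z_0)$ and $\cH\otimes\A$ is ample. Moreover, $\cH\otimes\A\otimes\M^{-2}$ is very ample, being the tautological bundle of a direct sum of two very ample line bundles. Let $Z_1$ be a general member of its linear system. Then $Z_1$ is smooth and transverse to $Z_0$, and
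$$\cO(Z_0+Z_1)=(\cH\otimes\M^{-1})^2.$$

Let $\rho:Y_0\to Z$ be the associated double cover branched along $Z_0+Z_1$, so that $\rho_*\cO_{Y_0}=\cO_Z\oplus(\M\otimes\cH^{-1})$. It is geometrically integral because the branch divisor is reduced and nonempty. It is smooth except over $Z_0\cap Z_1$, where it has a local equation $z^2=z_0z_1$ with $z_0,z_1$ part of a coordinate system on $Z$. These singularities are rational, and blowing up the singular locus gives a resolution $Y\to Y_0$.

Let $\widetilde\cL_l$ be the pullback of $\cL_l\otimes\cH$ to $Y$. It is nef and big. For $\n\in\NN_+^r$, pushing forward to $Z$ and then to $Q'$ gives
$$H^i(Y,\widetilde\cL^\n)=\bigoplus_{t=0}^{|\n|}H^i(Q',\A^t\otimes\cL^\n)\ \oplus\ \bigoplus_{t=0}^{|\n|-1}H^i(Q',\M\otimes\A^t\otimes\cL^\n).$$
The summands with $t\ge1$ vanish when $i\ge1$. When $i=0$, their dimensions are Euler characteristics, hence polynomials in $(t,\n)$, and their sum is a polynomial in $\n$. The two summands with $t=0$ are computed by (\ref{pushdown}) and Lemma \ref{bundle}.
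\end{proof}

\subsection{Cohomology of nef and big line bundles.} It remains to choose the curve in \S\ref{geom-sub} so that the line bundles constructed there are nef.

\begin{theorem}\label{rr}
Let $\kk$ be a field of characteristic zero and let $i\ge1$. For a function $f:\NN_+^r\to\NN$, the following are equivalent.
\begin{enumerate}
\item $f$ is a nullity function.
\item There are a smooth projective variety $Y$ and nef and big line bundles $\cL_1,\dots,\cL_r$ on $Y$ with $h^i(Y,\cL^\n)=f(\n)$ for all $\n\in\NN_+^r$.
\item There are a smooth projective variety $Y$, nef and big line bundles $\cL_1,\dots,\cL_r$ on $Y$, and $g\in\QQ[n_1,\dots,n_r]$ with $h^0(Y,\cL^\n)=f(\n)+g(\n)$ for all $\n\in\NN_+^r$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{main}, (2) implies (1). In the situation of (3), $g$ takes integer values, and $g^{\pm}=\max\{\pm g,0\}$ are log-space functions. So $f(\n)=\big(h^0(Y,\cL^\n)+g^-(\n)\big)-g^+(\n)$ is a nullity function by Theorem \ref{main} and Lemma \ref{subtract}.

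Assume (1). Let $C$ be an elliptic curve with origin $o$ and a rational point $o'$ of infinite order, for instance $y^2+y=x^3-x$ with $o'=(0,0)$. Put $\N=\cO(o'-o)$. For $\alpha\ne0$, all cohomology groups of $\N^\alpha$ vanish. Apply Proposition \ref{realize} with this choice. The line bundle $\cO_P(1)$ is nef, because $P$ is the projectivization of a sum of numerically trivial line bundles. Moreover, for $n\ge1$,
$$H^*(P,\cO(n))=\bigoplus_{\alpha=0}^nH^*(C,\N^\alpha)\otimes H^*(C,\N^{n-\alpha})=0.$$
Thus the $\cL_l$ are nef on $Q=P^c$, and $H^*(Q,\cL^\n)=0$ for $\n\in\NN_+^r$. Proposition \ref{absorb}, applied to $\F$ on $Q$, gives (3). Applied to $\F\boxtimes\cO(-i-1)$ on $Q\times\PP^i$, it gives (2).
\end{proof}

\begin{example}
By Remark \ref{examples}, each of the following occurs for some nef and big line bundle $\cL$ on a smooth projective variety $Y$ over $\QQ$, for all $n\ge1$.
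\begin{enumerate}
\item $h^0(Y,\cL^n)$ is a polynomial in $n$ plus $\pi(n)$.
\item $H^1(Y,\cL^n)\ne0$ if and only if $n$ is prime.
\item $h^1(Y,\cL^n)=\lfloor n^{3/2}\rfloor$.
\item $h^1(Y,\cL^n)=\lfloor\log_2n\rfloor$.
\end{enumerate}
\end{example}

\begin{remark}
Embed the variety of Theorem \ref{rr}(2) as in the proof of Theorem \ref{main}, and let $R$ be its multihomogeneous coordinate ring. Then $\dim H^{i+1}_B(R)_{(\n,-|\n|)}=f(\n)$ for $\n\in\NN_+^r$. So all these Hilbert functions already occur for coordinate rings of smooth varieties.
\end{remark}

\section{Multigraded regularity of coherent sheaves}\label{reg-sec}

Regularity involves all higher cohomology groups of several neighboring twists at once. To make a prescribed pattern visible, we must place it in $H^1$ and have no cohomology in higher degrees. This requires a different realization of the shift operators.

\subsection{A family over a cuspidal curve.} We shall express the shifts through derivations, and use each derivation as the gluing datum at a cusp.

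\begin{proposition}\label{cusp}
Let $f:\NN_+\to\NN$ be a nullity function. There are a projective variety $Y$, a nef line bundle $\cL$ and a coherent sheaf $\G$ on $Y$ such that
\begin{enumerate}
\item $h^1(Y,\G\otimes\cL^n)=f(n)$ for $n\gg0$;
\item for each line bundle $\M$, we have $H^i(Y,\G\otimes\M\otimes\cL^n)=0$ for all $i\ge2$ and $n\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a shift system for $f$ with $c$ counters. The ring $U=\bigoplus_{n\ge0}U_n$ is the Segre coordinate ring of $(\PP^1)^c$. Let $\xi_1,\dots,\xi_{4c}$ be its derivations $x_j\partial_{x_j}$, $y_j\partial_{y_j}$, $x_j\partial_{y_j}$ and $y_j\partial_{x_j}$. They preserve degrees. Taking transposes with respect to the monomial basis of $W_n$, we have
$$J=(y\partial_x)^T(1+x\partial_x)^{-1},\qquad J^*=(x\partial_y)^T(1+y\partial_y)^{-1}.$$
The two inverted operators are diagonal, and they are invertible because the characteristic is zero. Hence an equation $u_q=J_ju_p$ may be replaced by
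$$u_p=v+(x_j\partial_{x_j})^Tv,\qquad u_q=(y_j\partial_{x_j})^Tv,$$
where the new unknown $v$ is uniquely determined. The same applies to $J_j^*$. Next, take one copy $u^{(s)}\in U_n^a$ of the vector of all unknowns for each $s=1,\dots,4c$, and add equations saying that the copies agree. The system can then be written as $\sum_s(E_s^T+G_s^T\xi_s^T)u^{(s)}=0$, where $E_s$ and $G_s$ are $a\times b$ matrices over $\kk$. By transposing, we see that $f(n)$ is the dimension of the cokernel of
$$\theta_n:U_n^b\to\bigoplus_sU_n^a,\qquad g\mapsto(E_sg+G_s\xi_sg)_s.$$

Let $z$ be an affine coordinate on $\PP^1$, and denote $d/dz$ by a prime. Let $\Gamma$ be the projective cuspidal curve whose local functions are the local functions $g$ on $\PP^1$ with $g'(s)=0$ for $s=1,\dots,4c$. Let $\nu:\PP^1\to\Gamma$ be the normalization. For a local section $g$ of $\widetilde\R=\nu_*\cO_{\PP^1}\otimes U$ near $s$, put
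$$\delta_s(g)=\xi_s(g(s))-g'(s)\in U.$$
Then $\delta_s(gh)=\delta_s(g)h(s)+g(s)\delta_s(h)$. So the sections killed by all $\delta_s$ form a graded $\cO_\Gamma$-subalgebra $\R\subseteq\widetilde\R$.

Near $s$, the linear substitution $1+(z-s)\xi_s$ of the variables is invertible, and it induces an automorphism $\gamma$ of $\widetilde\R$. We have $\gamma g\equiv g+(z-s)\xi_sg$ modulo $(z-s)^2$, and so $\delta_s(\gamma g)=-g'(s)$. Thus $\gamma$ carries $\cO_\Gamma\otimes U$ onto $\R$ near $s$. It follows that $\pi:Y=\operatorname{Proj}\R\to\Gamma$ is a locally trivial bundle with fiber $(\PP^1)^c$, and that $\cL=\cO_Y(1)$ is relatively ample. The base change of $Y$ along $\nu$ is $\PP^1\times(\PP^1)^c$, on which $\cL$ becomes $\cO(0,1,\dots,1)$. Therefore $\cL$ is nef.

Let $U_{(s)}$ be the skyscraper sheaf with stalk $U$ at the cusp $s$, regarded as a quotient of $\R$ by evaluation. Both evaluation and $\delta_s$ are $\R$-linear maps $\widetilde\R\to U_{(s)}$. Define a map of finitely generated graded $\R$-modules
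$$\widetilde\R^{\,b}\oplus\big(\nu_*\cO_{\PP^1}(-1)\otimes U\big)^{4ca}\longrightarrow\bigoplus_sU_{(s)}^a$$
as follows. On $\widetilde\R^{\,b}$ it is $g\mapsto(E_sg(s)+G_s\delta_s(g))_s$. Each of the remaining $4ca$ summands maps by evaluation onto its own summand of the target. This map is surjective, and we let $\K$ be its kernel. In degree $n$, the source has no $H^1$, and its global sections are the constant vectors $g\in U_n^b$. On these the map is $\theta_n$. Hence $h^1(\Gamma,\K_n)=f(n)$ for $n\ge1$.

Let $\G$ be the sheaf on $Y$ associated to $\K$. For $n\gg0$, Serre's theorems give $\pi_*(\G\otimes\cL^n)=\K_n$, and for each fixed $\M$ the higher direct images of $\G\otimes\M\otimes\cL^n$ vanish. Since $\Gamma$ is a curve, (1) and (2) follow.
\end{proof}

\subsection{The boundary of the regularity region.} We now embed $Y$ so that just one of the groups in the definition of regularity can be nonzero.

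\begin{theorem}\label{regthm}
Let $\kk$ be a field of characteristic zero. For a set $\Omega\subseteq\NN_+$, the following are equivalent.
\begin{enumerate}
\item $\Omega$ is the zero set of a nullity function.
\item There is a coherent sheaf $\F$ on some $\PP^{N_1}\times\PP^{N_2}$ such that, for $n\gg0$,
$$\min\{m\mid(n,m)\in\Reg(\F)\}=\begin{cases}-2n&\text{if } n\in\Omega,\\-2n+1&\text{if } n\notin\Omega.\end{cases}$$
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (2). By Mumford's lemma, $(n,-2n)\in\Reg(\F)$ if and only if the finite sum $\sum_{i\ge1}\sum_{|\p|=i}h^i(\F((n,-2n)-\p))$ is zero. This sum is a nullity function by Proposition \ref{necessary}. Changing finitely many of its values gives (1).

Conversely, let $\Omega$ be the zero set of a nullity function $f$, and take $Y,\cL,\G$ from Proposition \ref{cusp}. By Fujita's theorem, there is a very ample $\A$ such that $\A^2\otimes\cL$ is very ample and $H^1(\G\otimes\A^t\otimes\cL^n)=0$ for all $t\ge1$ and $n\ge0$. Embed $Y$ in $\PP^{N_1}\times\PP^{N_2}$ by $\A^2\otimes\cL$ and $\A$, and put $\F'=\G(1,0)$. Then
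$$\F'(m_1,m_2)=\G\otimes\A^{2m_1+m_2+2}\otimes\cL^{m_1+1}.$$
Let $\m=(n,-2n+\epsilon)$ with $\epsilon\in\{0,1\}$. For $n\gg0$, Proposition \ref{cusp}(2) shows that $H^i(\F'(\m-\p))=0$ whenever $|\p|=i\ge2$; only the finitely many $\p$ with $|\p|\le\dim Y$ need to be considered. The two remaining groups are
\begin{align*}
H^1(\F'(\m-\e_1))&=H^1(\G\otimes\A^{\epsilon}\otimes\cL^n),\\
H^1(\F'(\m-\e_2))&=H^1(\G\otimes\A^{\epsilon+1}\otimes\cL^{n+1})=0.
\end{align*}
The first is zero if $\epsilon=1$ and has dimension $f(n)$ if $\epsilon=0$. By Mumford's lemma, for $n\gg0$ the sheaf $\F'$ is $(n,-2n+1)$-regular, and it is $(n,-2n)$-regular exactly when $n\in\Omega$.

Finally, embed $\PP^1$ in $\PP^{N_1}\times\PP^{N_2}$ so that $\cO(1,0)$ and $\cO(0,1)$ have degrees $2$ and $1$. Let $\F''$ be the direct image of $\cO_{\PP^1}(1)$. Then $\Reg(\F'')=\{\m\mid 2m_1+m_2\ge0\}$. The sheaf $\F=\F'\oplus\F''$ satisfies (2).
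\end{proof}

\subsection{Undecidability.} We conclude by showing that no algorithm can describe the eventual behavior of these invariants along arithmetic progressions, even for a single variety or sheaf.

\begin{corollary}\label{undec}
There are smooth projective varieties $Y,Y'$ with nef and big line bundles $\cL,\cL'$, and a coherent sheaf $\F$ on a product of two projective spaces, all defined over $\QQ$, for which each of the following questions about an input $a\in\NN_+$ is undecidable.
\begin{enumerate}
\item Is $H^1(Y,\cL^{an})=0$ for all $n\ge1$?
\item Is $h^0(Y',(\cL')^{an})$ a polynomial in $n$ for $n\gg0$?
\item Is $\F$ $(an,-2an)$-regular for all $n\gg0$?
\end{enumerate}
\end{corollary}

\begin{proof}
Number the Turing machines with binary tape alphabet so that the binary expansion of $j$ encodes the $j$th machine. Let $p_j$ be the $j$th prime. Put $f(n)=1$ if $n=p_j^t$ with $t\ge1$ and the $j$th machine halts on the empty input within $t$ steps. Put $f(n)=0$ otherwise. Since $j\le n$ and $t\le\log_2n$, this is a log-space function.

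If the $j$th machine does not halt, then $f(p_jn)=0$ for all $n$. If it halts, then $f(p_jn)$ takes each of the values $0$ and $1$ infinitely often. Apply Theorems \ref{rr} and \ref{regthm} to $f$. For $a=p_j$, each of the three questions has a positive answer exactly when the $j$th machine does not halt.
\end{proof}

\end{document}
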